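\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\par\noindent\textsc{Proof-} }{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Res}{\mathcal{R}}

\begin{document}

\title{Construction of null controls for semilinear heat equations beyond the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fern\'andez-Cara and Zuazua showed in 2000 that the equation $y_t-\Delta y+g(y)=f1_\omega$ is null controllable when $g(r)=o(|r|\ln^{3/2}|r|)$. The known convergent constructions of a control, which begin with the least-squares method of Lemoine, Mar\'{\i}n-Gayte and M\"unch, do not go past this exponent. We prove controllability, in any time and any dimension, for a class of nonlinearities that contains $\beta r\ln^p(1+|r|)$ for all $\beta\in\R$ when $p\le2$, and for all $\beta<0$ when $p\le3$. For regular dissipative nonlinearities our growth condition is also necessary. If $g'$ is locally H\"older continuous with exponent $\alpha$, a damped Newton method with finitely many restarts converges uniformly to a controlled pair from every initial guess, with order $1+\alpha$. No growth condition is imposed on $g'$. The proofs use a Carleman weight built from the nonlinearity, along which the leading part of $g(y)/y$ is frozen.
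\end{abstract}

\section{Introduction}

In this paper $\Omega$ is a bounded domain of class $C^2$ in $\R^d$, with $d\ge1$ arbitrary, $\omega\subset\Omega$ is open and non-empty, and $T>0$. With $Q_T=\Omega\times(0,T)$, $q_T=\omega\times(0,T)$ and $\Sigma_T=\partial\Omega\times(0,T)$, the control system under study is
\begin{equation}\label{heat}
\left\{
\begin{aligned}
&y_t-\Delta y+g(y)=f1_\omega\quad\text{in }Q_T,\\
&y=0\ \text{ on }\Sigma_T,\qquad y(\cdot,0)=u_0\ \text{ in }\Omega,
\end{aligned}
\right.
\end{equation}
where $g:\R\to\R$ is locally Lipschitz. A \emph{bounded trajectory} is a pair $(y,f)$ that solves the first line of \eqref{heat}, with $f\in L^2(q_T)$ and
$$
y\in\mathcal Y:=L^\infty(Q_T)\cap L^2(0,T;H^1_0(\Omega))\cap H^1(0,T;H^{-1}(\Omega)).
$$
We call \eqref{heat} \emph{controllable} at time $T$ if, given $u_0\in L^\infty(\Omega)$ and a bounded trajectory $(y^\star,f^\star)$, some bounded trajectory starting from $u_0$ satisfies $y(\cdot,T)=y^\star(\cdot,T)$. \emph{Null controllability} is the case $g(0)=0$, $(y^\star,f^\star)=(0,0)$. Data in $L^2(\Omega)$ are treated in Remark \ref{remL2}.

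Two classical results delimit the problem.

\begin{theorem}[\cite{FCZ}]\label{thFCZ}
If $g'$ satisfies a suitable polynomial bound and $g(r)=o(|r|\ln^{3/2}|r|)$ as $|r|\to\infty$, then \eqref{heat} is controllable at every time $T>0$.
\end{theorem}

\begin{theorem}[\cite{FCZ}, \cite{AT}]\label{thneg}
Let $p>2$ and $\Omega\setminus\overline\omega\ne\emptyset$. For the even function $g(r)=\int_0^{|r|}\ln^p(1+\sigma)\,d\sigma$, null controllability fails at every time. For the dissipative function $g(r)=r\ln^p(1+|r|)$, it fails at small times.
\end{theorem}

The range $3/2\le p\le2$ was left open in \cite{FCZ}. Le Balc'h \cite{LB} obtained null controllability in \emph{large} time when $g(r)=o(|r|\ln^2|r|)$, $g>0$ on $(0,\infty)$ and $1/g$ is integrable at $+\infty$. As he points out, this leaves aside small times, the exponent $p=2$, and the model blow-up nonlinearity $g(r)=-r\ln^p(1+|r|)$.

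Theorem \ref{thFCZ} comes from Kakutani's theorem and gives no way of computing a control. Lemoine, Mar\'{\i}n-Gayte and M\"unch \cite{LMM} introduced a least-squares algorithm, equivalent to a damped Newton method, which converges to a controlled pair from any initial guess, with order $1+\alpha$. They assume that $d\le3$ and that $g'$ is bounded and uniformly $\alpha$-H\"older. For $d=1$, Lemoine and M\"unch \cite{LM} replaced the boundedness of $g'$ by
\begin{equation}\label{old}
\limsup_{|r|\to\infty}\frac{|g'(r)|}{\ln^{3/2}|r|}\le\beta_0,\qquad\beta_0\text{ small enough}.
\end{equation}
Under \eqref{old}, Ervedoza, Lemoine and M\"unch \cite{ELM} found a contracting, hence linearly convergent, iteration in several dimensions; see \cite{BLM} for boundary controls. The exponent $3/2$ in all these works reflects the power $\|A\|_\infty^{2/3}$ in the observability constant for a bounded potential $A$. That power cannot be lowered for parabolic systems \cite{DZZ}.

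Our purpose is to go past this exponent, both for the existence of controls and for their construction. Hypothesis (H) of Section \ref{secLS} covers the following nonlinearities, with no smallness condition:
\begin{itemize}
\item[(i)] $g(r)=\beta r\ln^p(1+|r|)$, with $\beta\in\R$ and $0<p\le2$;
\item[(ii)] $g(r)=-\beta r\ln^p(1+|r|)$, with $\beta>0$ and $2<p\le3$;
\item[(iii)] any locally Lipschitz function that is $O\big(|r|\ln^{3/2}|r|\,(\ln\ln|r|)^2\big)$ at infinity, and the sum of such a function with one from (i) or (ii).
\end{itemize}
Under (H), system \eqref{heat} is controllable at every time (Theorem \ref{thcontrol}). If moreover $g'$ is locally $\alpha$-H\"older, a damped Newton method with a restart rule converges in $L^\infty$ to a controlled pair, from any initial guess and with order $1+\alpha$ (Theorem \ref{thmain}). Started from an explicit guess, it never restarts when $g'(r)=O(\ln^{3/2}|r|\,(\ln\ln|r|)^2)$, a condition already weaker than \eqref{old}. For regular odd dissipative $g$, null controllability at all times holds exactly when the Keller--Osserman integral diverges (Theorem \ref{thKO}).

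Case (i) settles the whole range $3/2\le p\le2$ for the odd model nonlinearities. Case (ii) shows that $p=2$ is not the threshold for the focusing one, although uncontrolled solutions may then blow up at a single point (see \cite{LBS} and its references). Two limitations should be stated. We do not treat every $g$ of size $|r|\ln^p|r|$ with $3/2<p\le2$: even functions of that size do not satisfy (H). Also, the restart points come from a finite search whose cost we do not estimate.

The idea is the following. As in \cite{ELM}, we look for the state in the form $y=e^wz$, with $w$ a Carleman weight, and treat a nonlinear term as a source. For $g$ as in (i), where $w$ is large, one has roughly
$$
g(y)/y\approx\beta(w+\ln|z|)^p=\beta w^p+O\big(w^{p-1}\,|\ln|z||\big).
$$
The term $\beta w^p$ is too large to be a perturbation. But it is smooth and independent of the unknown, so we keep it in the linear operator, where it affects the Carleman estimate mainly through its derivatives. Zhu and Zhuge \cite{ZZ} exploit this effect for linear equations with Lipschitz potentials. Only the second term, smaller by almost a factor $w$, is treated as a source. The weight is defined by a differential equation adapted to $g$, and this removes all smallness conditions.

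Section \ref{seclin} contains the linear theory. Section \ref{secLS} introduces the error functional and proves the controllability and convergence theorems. Section \ref{secex} checks the examples and proves optimality in the dissipative case. Section \ref{secconcl} lists open questions.

We write $\|\cdot\|_q$ for the norm of $L^q(Q_T)$, extend functions on $q_T$ by zero, and set $\sigma_+=\max(\sigma,0)$ and $\ln_+=(\ln)_+$. The weights depend on two parameters $\lambda,s\ge1$. The letters $C,c$ denote positive constants that depend only on $\Omega,\omega,T$, whereas $K$ may depend on $\lambda$, $s$ and all the data. ``For $s$ large'' means for all $s\ge s_0$, where $s_0$ depends on $\lambda$ and the data. For functions on $Q_T$, the symbol $o(\cdot)$ refers to $s\to\infty$ with $\lambda$ fixed, uniformly in $Q_T$. Finally,
$$
D:=d+2,\qquad\kappa:=4D+1.
$$

\section{A controllability result for a linear heat equation with a potential tied to the weight}\label{seclin}

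\subsection{The weights}

A \emph{gauge} is a function $\ell\in C^2([0,\infty))$ such that
\begin{gather}
\ell\ge1,\qquad\ell'\ge1,\qquad\ell''\ge0,\qquad\lim_{\sigma\to\infty}\ell''(\sigma)=0,\label{reg}\\
\int_0^\infty\frac{d\sigma}{\ell(\sigma)}=\infty.\label{osgood}
\end{gather}
The functions $1+\sigma$ and $\ell_*(\sigma):=(e+\sigma)\ln(e+\sigma)$ are gauges. So is the product of a gauge by a constant larger than one. To $\ell$ we associate the increasing function
$$
h:=(\ell^3\ell')^{1/2}.
$$
From \eqref{reg} and $(\ell'^2)'=2\ell''\ell'$ we get
\begin{equation}\label{ellprop}
\ell(\sigma)\ge1+\sigma,\qquad\text{and}\qquad\ell(\sigma)=O(\sigma^2),\quad\ell'(\sigma)^2=o(\ell(\sigma))\quad\text{as }\sigma\to\infty.
\end{equation}
We fix a gauge $\ell$ and a function $a\in C^1(\R)$ that vanishes on $(-\infty,0]$ and satisfies one of the following conditions:
\begin{itemize}
\item[(A1)] $|a'|\le\ell\ell'$ on $[0,\infty)$;
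\item[(A2)] $a(\sigma)=-\beta\sigma_+^p$ with $\beta>0$ and $2<p\le3$, and $\ell\ge\ell_*$.
\end{itemize}

By \cite{FI} (see also \cite[Lemma 2.68]{Coron}), there is $\psi\in C^2(\overline\Omega)$ with $0<\psi\le1$ in $\Omega$, $\psi=0$ on $\partial\Omega$ and $|\nabla\psi|\ge c$ on $\overline\Omega\setminus\omega$. Let $I\subset(0,T)$ be a compact interval. Choose $\theta\in C^2(0,T)$ with $\theta\ge1$, $\theta=1$ on $I$, $\theta=1/t$ near $0$ and $\theta=1/(T-t)$ near $T$. Then $\theta'/\theta^2$ and $\theta''/\theta^3$ are bounded. Let $\Phi$ solve
\begin{equation}\label{ode}
\Phi'=2\lambda\,\ell(\Phi),\qquad\Phi(0)=4e^\lambda s.
\end{equation}
By \eqref{osgood}, $\Phi$ exists on $[0,1]$ for all $\lambda$ and $s$. This is the only use of \eqref{osgood} in Sections \ref{seclin} and \ref{secLS}. We set $\varphi:=\Phi(\psi(x))$, $\xi:=s\theta(t)e^{\lambda\psi(x)}$ and
\begin{equation}\label{weights}
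\begin{aligned}
w&:=\tfrac12\varphi+\xi-2e^\lambda s\theta,&\qquad m&:=\lambda\big(\ell(\varphi)+\xi\big),\\
n&:=\lambda^2\big(2(\ell\ell')(\varphi)+\xi\big),&\gamma&:=m\big(n+|a'(w)|\big)^{1/2}.
\end{aligned}
\end{equation}
Thus $w$ is the weight of Fursikov and Imanuvilov plus the time-independent term $\varphi/2$, and
\begin{equation}\label{grad}
\nabla w=m\nabla\psi,\qquad\nabla m=n\nabla\psi,\qquad\nabla^2w=n\,\nabla\psi\otimes\nabla\psi+m\nabla^2\psi.
\end{equation}
Since $w$ is bounded above, $a(w)\in L^\infty(Q_T)$. A tilde marks the weights obtained when $s$ is replaced by another value $\tilde s$.

\begin{lemma}\label{lemw}
Let $\lambda\ge1$. For $s$ large, $w\ge s$ on $\Omega\times I$, and in $Q_T$
\begin{gather}
m\ge\lambda s\theta,\qquad w+\kappa\ln m+1\le\varphi,\label{w1}\\
n+|\nabla n|+|w_t|+|m_t|=o(m^2),\qquad w_{tt}=o(m^3),\label{w2}\\
\lambda m^3\le\gamma^2\le m^4,\qquad h(\varphi)\le\gamma/\lambda,\qquad\sup_{\sigma\le\varphi}|a(\sigma)|\le m^3,\label{w3}\\
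m|a(w)|\le\gamma^2/\lambda,\qquad-a'(w)\ge|a'(w)|-n/\lambda.\label{w4}
\end{gather}
Moreover, for all $\varepsilon>0$, $j\ge0$ and $\tilde s>s$,
\begin{equation}\label{w5}
e^{\varepsilon w}m^j\in L^\infty(Q_T),\qquad e^{\tilde w-w}\tilde m^j\in L^\infty(Q_T).
\end{equation}
\end{lemma}
\begin{proof}
We have $\varphi\ge4e^\lambda s$ and $\xi\ge s\theta$. This gives $w\ge s$ where $\theta=1$, and $m\ge\lambda s\theta$. Next, $w\le\varphi/2-\xi$, while $\ln m=o(\varphi+\xi)$ by \eqref{ellprop}. Hence \eqref{w1} holds.

By \eqref{reg} and \eqref{ellprop}, $\ell\ell'$ and $\ell(\ell\ell')'$ are $o(\ell^2)$ at infinity. Therefore $n$ and $\nabla n=\lambda^3\big(4(\ell(\ell\ell')')(\varphi)+\xi\big)\nabla\psi$ are $o(m^2)$. Up to factors independent of $s$, the quantity $|w_t|+|m_t|$ is bounded by $s\theta^2\le m^2/s$, and $|w_{tt}|$ by $s\theta^3\le m^3/s^2$. This proves \eqref{w2}.

Since $\ell'\ge1$, we have $n\ge\lambda m$ and so $\gamma^2\ge\lambda m^3$. Also $\gamma^2\ge m^2n\ge\lambda^4h(\varphi)^2$. The rest of \eqref{w3} and \eqref{w4} follows from $w\le\varphi$ and the next observations.
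\begin{itemize}
\item Under (A1), for $\sigma\le\varphi$, we have $2|a'(\sigma)|\le n/\lambda^2$ and $|a(\sigma)|\le\ell(\varphi)^2/2\le m^2$.
\item Under (A2), $m\ge\lambda\varphi\ln\varphi$, so $\varphi=o(m)$. Thus $a'(\sigma)=o(m^2)$ and $a(\sigma)=o(m^3)$ uniformly for $\sigma\le\varphi$. Moreover $a'\le0$ and $|a(w)|=w_+|a'(w)|/p\le m|a'(w)|/\lambda$.
\end{itemize}
Finally, \eqref{w5} follows from $m+\tilde m\le K\theta$, $w\le K-\theta$ and $\tilde w-w\le K-(\tilde s-s)\theta$.
\end{proof}

\subsection{The Carleman estimate}

For $A\in L^\infty(Q_T)$, let $L_A=\partial_t-\Delta+A$ and $L_A^\star=-\partial_t-\Delta+A$. The conjugated operators are $P_Az:=e^{-w}L_A(e^wz)$ and
$$
P_A^\star u:=e^wL_A^\star(e^{-w}u)=-u_t-\Delta u+2\nabla w\cdot\nabla u+\big(A+w_t+\Delta w-|\nabla w|^2\big)u.
$$
Let $\mathcal H:=H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega)\cap H_0^1(\Omega))$, and let $\mathcal P_0$ be the set of elements of $\mathcal H$ that vanish near $t=0$ and near $t=T$. We call $A$ \emph{adapted} if
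$$
|A-a(w)|\le\gamma/\lambda\quad\text{in }Q_T.
$$

\begin{lemma}\label{lemcarl}
There is $\lambda_0$, depending only on $\Omega$ and $\omega$, such that for $\lambda\ge\lambda_0$, $s$ large and $A$ adapted,
\begin{equation}\label{carl}
\|\gamma u\|_2^2\le C\big(\|P_A^\star u\|_2^2+\|\gamma u1_\omega\|_2^2\big)\qquad\forall u\in\mathcal P_0.
\end{equation}
For the same $\lambda,s$ and any $\rho>0$, the inequality holds for all $A$ with $\|A\|_\infty\le\rho$, with a constant $K_\rho$ in place of $C$.
\end{lemma}
\begin{proof}
\emph{Adapted potentials.} Let $c_0:=1+\max|\Delta\psi|+2\max|\nabla^2\psi|$ and
$$
W:=a(w)+w_t-|\nabla w|^2,\qquad\mu:=n|\nabla\psi|^2+c_0m,\qquad\delta:=\mu-\Delta w=(c_0-\Delta\psi)m.
$$
The functions $W$ and $\mu$ are $C^1$, and $0\le\delta\le Cm$. We split $P^\star_{a(w)}u+\delta u=S_1u+S_2u$, where
$$
S_1u:=-\Delta u+Wu,\qquad S_2u:=-u_t+2\nabla w\cdot\nabla u+\mu u.
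$$
Integration by parts over $Q_T$ gives $\iint u_t\Delta u=0$ and, with $\nu$ the outer normal,
\begin{align*}
-2\iint\Delta u\,\nabla w\cdot\nabla u&=\iint\big(2\nabla^2w(\nabla u,\nabla u)-\Delta w|\nabla u|^2\big)-\int_{\Sigma_T}\partial_\nu w\,|\partial_\nu u|^2,\\
-\iint\mu u\Delta u&=\iint\big(\mu|\nabla u|^2+u\nabla\mu\cdot\nabla u\big),\\
\iint Wu\,S_2u&=\iint Zu^2,\qquad Z:=\tfrac12W_t-\nabla w\cdot\nabla W+\delta W.
\end{align*}
On $\Sigma_T$ we have $\partial_\nu w=m\,\partial_\nu\psi\le0$. By \eqref{grad} and the choice of $c_0$,
$$
2\nabla^2w(\nabla u,\nabla u)+\delta|\nabla u|^2\ge m|\nabla u|^2.
$$
By \eqref{w2}, $|\nabla\mu|\le m^2$ for $s$ large, so that $|u\nabla\mu\cdot\nabla u|\le m|\nabla u|^2+m^3u^2$. Adding up,
\begin{equation}\label{cross}
\iint S_1u\,S_2u\ge\iint(Z-m^3)u^2.
\end{equation}
We now expand
\begin{align*}
Z={}&2\nabla^2w(\nabla w,\nabla w)-a'(w)|\nabla w|^2+\Big[\tfrac12a'(w)w_t+\delta a(w)\Big]\\
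&+\Big[\tfrac12w_{tt}-2\nabla w\cdot\nabla w_t+\delta\big(w_t-|\nabla w|^2\big)\Big].
\end{align*}
The first term is at least $2nm^2|\nabla\psi|^4-Cm^3$. By \eqref{w4}, the second is at least $|a'(w)|m^2|\nabla\psi|^2-C\gamma^2/\lambda$. For $s$ large, the first bracket is bounded in modulus by $C\gamma^2/\lambda$, by \eqref{w2} and \eqref{w4}. The second bracket is bounded by $Cm^3$, by \eqref{w2} and $\nabla w_t=m_t\nabla\psi$. Since $m^3\le\gamma^2/\lambda$, we obtain
$$
Z-m^3\ge c\,\gamma^21_{\Omega\setminus\omega}-C\gamma^2/\lambda.
$$
On the other hand, for adapted $A$,
$$
2\iint S_1u\,S_2u\le\big\|P_A^\star u+(a(w)-A+\delta)u\big\|_2^2\le2\|P_A^\star u\|_2^2+\frac C\lambda\|\gamma u\|_2^2.
$$
The constants above depend only on $\psi$. With \eqref{cross}, this gives \eqref{carl} for $\lambda\ge\lambda_0$.

\emph{Bounded potentials.} Let $\|A\|_\infty\le\rho$. Apply \eqref{carl} with the potential $a(w)$ and write $P^\star_{a(w)}=P_A^\star+a(w)-A$. The function $a(w)-A$ is bounded, while $\gamma\ge\theta\to\infty$ as $t\to0$ or $t\to T$. So there is a compact interval $J\subset(0,T)$, independent of $A$ and $u$, such that
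\begin{equation}\label{mid}
\|\gamma u\|_2^2\le K_\rho\big(\|P_A^\star u\|_2^2+\|\gamma u1_\omega\|_2^2+\|u\|^2_{L^2(\Omega\times J)}\big).
\end{equation}
We use the first part again, with the same $\ell$ and $\lambda$, with $a$ replaced by $0$, and with $\tilde s>s$ so large that $\rho\le\tilde\gamma/\lambda$. Applied to $e^{\tilde w-w}u$, it gives
$$
\|\tilde\gamma e^{\tilde w-w}u\|_2^2\le C\big(\|e^{\tilde w-w}P_A^\star u\|_2^2+\|\tilde\gamma e^{\tilde w-w}u1_\omega\|_2^2\big).
$$
The weights here are bounded on $Q_T$ by \eqref{w5}, and bounded away from zero on $\Omega\times J$. This controls the last term of \eqref{mid}.
\end{proof}

\subsection{Controls with pointwise bounds}

For $0\le i\le D$, let $q_i:=2D/(D-i)$, so that $q_0=2$ and $q_D=\infty$, and set
$$
\|\phi\|_{(i)}:=\max_{0\le j\le i}\|m^{-4j}\phi\|_{q_j}.
$$
The control below is that of Fursikov and Imanuvilov \cite{FI}. Improving its integrability by a bootstrap is an idea of Barbu \cite{Barbu}. What we need is that the constants do not depend on $s$.

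\begin{prop}\label{proplin}
Let $\lambda\ge\lambda_0$, $s$ large and $A\in L^\infty(Q_T)$. There is a linear map $b\mapsto(z,v)$, defined on $L^2(Q_T)$, such that $F:=e^wv$ belongs to $L^2(q_T)$ and $Y:=e^wz$ is a weak solution of
\begin{equation}\label{lin}
L_AY=F1_\omega+e^w\gamma b\ \text{ in }Q_T,\qquad Y=0\ \text{ on }\Sigma_T,\qquad Y(\cdot,0)=Y(\cdot,T)=0.
\end{equation}
The map $b\mapsto z/\gamma$ is compact in $L^2(Q_T)$. If $A$ is adapted, then
\begin{equation}\label{gain}
\|z\|_{(i+1)}+\|\gamma^{-2}v\|_{(i+1)}\le C_0\|b\|_{(i)},\qquad0\le i<D,
\end{equation}
with $C_0=C_0(\Omega,\omega,T)$. In particular,
\begin{equation}\label{point}
|z|+m^{-4}|v|\le C_0\,m^{\kappa-1}\|b\|_{(D-1)}\quad\text{a.e. in }Q_T.
\end{equation}
If one only knows that $\|A\|_\infty\le\rho$, both estimates hold with a constant $K_\rho$ in place of $C_0$.
\end{prop}
\begin{proof}
We write the proof for adapted $A$, in which case $|A|\le2m^3$ by \eqref{w3}. In the other case only the constants change.

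Let $\mathcal P$ be the completion of $\mathcal P_0$ for the scalar product
$$
(u,\phi)_{\mathcal P}:=\iint_{Q_T}P_A^\star u\,P_A^\star\phi+\iint_{q_T}\gamma^2u\phi.
$$
By \eqref{carl} and the Riesz theorem, a unique $u\in\mathcal P$ satisfies $(u,\phi)_{\mathcal P}=\iint\gamma b\,\phi$ for all $\phi\in\mathcal P$. We set $z:=P_A^\star u$ and $v:=-\gamma^2u1_\omega$. Then
\begin{equation}\label{L2}
\|z\|_2+\|\gamma u\|_2\le C\|b\|_2,
\end{equation}
and, for all $\phi\in\mathcal P_0$,
\begin{equation}\label{dual}
\iint z\,P_A^\star\phi=\iint(\gamma b+v)\phi,\qquad\iint u\,P_A\phi=\iint z\phi.
\end{equation}

Replacing $\phi$ by $e^w\phi$ in the first identity gives $\iint YL_A^\star\phi=\iint(F+e^w\gamma b)\phi$. By \eqref{w5}, the functions $\theta Y$, $F$ and $e^w\gamma b$ are in $L^2(Q_T)$. We may therefore use cut-off functions of $t$, with derivatives bounded by a multiple of $\theta$, to extend this identity to all $\phi\in\mathcal H$. The test functions with $\phi(\cdot,T)=0$ identify $Y$, by transposition, with the weak solution starting from $0$. The remaining ones then give $Y(\cdot,T)=0$. This proves \eqref{lin}.

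For \eqref{gain}, consider the weak solution of $\zeta_t-\Delta\zeta=H_0+\operatorname{div}H$ with zero initial and boundary values. The map $(H_0,H)\mapsto\zeta$ is bounded from $L^2$ to $L^{2D/d}\subset L^{q_1}$, by the energy estimate and the parabolic Sobolev embedding. It is bounded from $L^{q_{D-1}}$ to $L^\infty$, because $q_{D-1}=2D>d+2$; see \cite[Ch.~III, Theorem 7.1]{LSU}. By the Riesz--Thorin theorem,
\begin{equation}\label{smooth}
\|\zeta\|_{q_{i+1}}\le C\big(\|H_0\|_{q_i}+\|H\|_{q_i}\big),\qquad0\le i<D.
\end{equation}
Fix $i$, and let $j:=4(i+1)$ and $w_j:=w+j\ln m$. Then
$$
P_A^\star(m^{-j}\phi)=m^{-j}\big(-\phi_t-\Delta\phi+2\nabla w_j\cdot\nabla\phi+V_j\phi\big),\qquad V_j:=A+\partial_tw_j+\Delta w_j-|\nabla w_j|^2.
$$
By \eqref{grad} and \eqref{w2}, $|\nabla w_j|\le Cm$ and $|V_j|\le Cm^3$. We test the first identity of \eqref{dual} with $m^{-j}\phi$ and remove the cut-off as above, using $\theta m^{-j}z\in L^2(Q_T)$. It follows that $\zeta=m^{-j}z$ is the solution associated with
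$$
H=2\zeta\nabla w_j,\qquad H_0=m^{-j}(\gamma b-\gamma^2u1_\omega)-V_j\zeta.
$$
Since $\gamma\le m^2$, we have $|H_0|+|H|\le Cm^{-4i}(|z|+|u|+|b|)$. The second identity of \eqref{dual} gives the same conclusion for $m^{-j}u$, with time reversed and with $w-j\ln m$ in place of $w_j$. Hence, by \eqref{smooth},
$$
\|z\|_{(i+1)}+\|u\|_{(i+1)}\le C\big(\|z\|_{(i)}+\|u\|_{(i)}+\|b\|_{(i)}\big).
$$
Induction on $i$, starting from \eqref{L2}, yields \eqref{gain}. The case $i=D-1$ yields \eqref{point}.

Finally, the case $i=0$ shows that $b\mapsto m^{-4}z$ is bounded with values in $L^2(0,T;H_0^1(\Omega))\cap H^1(0,T;H^{-1}(\Omega))$. By the Aubin--Lions lemma, $b\mapsto z$ is compact with values in $L^2(\Omega\times J)$ for every compact $J\subset(0,T)$. Since $1/\gamma\to0$ uniformly as $t\to0$ or $t\to T$, estimate \eqref{L2} shows that $b\mapsto z/\gamma$ is compact in $L^2(Q_T)$.
\end{proof}

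\section{The minimization method and its analysis}\label{secLS}

Our assumption on the locally Lipschitz function $g$ is the following.
\begin{itemize}
\item[\bf(H)] There are a gauge $\ell$ and a function $a\in C^1(\R)$, vanishing on $(-\infty,0]$ and satisfying (A1) or (A2), such that
$$
\big|g(r)-r\,a(\ln|r|)\big|\le|r|\,h(\ln|r|)\qquad\text{for }|r|\ge1.
$$
\end{itemize}
It places no restriction on $g'$. In this section we assume (H), and we fix $u_0\in L^\infty(\Omega)$ and a bounded trajectory $(y^\star,f^\star)$.

\subsection{The error functional}

The residual of a pair is $\Res(y,f):=y_t-\Delta y+g(y)-f1_\omega$. The uncontrolled solution $\bar y$ starting from $u_0$ exists and is bounded on some interval $[0,t_0]$, with $0<t_0<T$. We take $I=[t_0/3,2t_0/3]$ in the definition of the weights. Let $\chi\in C^\infty([0,T])$ be equal to $1$ before $I$ and to $0$ after $I$, and set
$$
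\hat y:=\chi\bar y+(1-\chi)y^\star,\qquad\hat f:=(1-\chi)f^\star.
$$
Then $\hat y$ joins $u_0$ to $y^\star(\cdot,T)$. Its residual
$$
\hat R:=\Res(\hat y,\hat f)=\chi'(\bar y-y^\star)+g(\hat y)-\chi g(\bar y)-(1-\chi)g(y^\star)
$$
is bounded and vanishes outside $\Omega\times I$. By Lemma \ref{lemw}, for $s$ large,
\begin{equation}\label{hat}
|e^{-w}\hat R|\le1,\qquad\|\hat y\|_\infty+e^wm^\kappa\le e^\varphi\quad\text{in }Q_T.
\end{equation}

Following \cite{LMM}, we measure a pair by a weighted norm of its residual. To handle all dimensions we use a supremum norm instead of a Hilbert norm:
$$
E(y,f):=\|e^{-w}\Res(y,f)\|_\infty,
$$
$$
\A:=\big\{(y,f):\ y\in\mathcal Y,\ f-\hat f\in L^\infty(q_T),\ y(\cdot,0)=u_0,\ y(\cdot,T)=y^\star(\cdot,T),\ E(y,f)<\infty\big\}.
$$
The set $\A$ contains $(\hat y,\hat f)$, and every zero of $E$ in $\A$ solves the control problem.

\subsection{Existence of a zero of $E$}

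We look for the state in the form $y=\hat y+e^wz$. Once the potential $a(w)$ is taken out, the remaining nonlinear term is
$$
N(x,t,z):=e^{-w}\big(g(\hat y+e^wz)-g(\hat y)\big)-a(w)z.
$$
The next lemma is the central estimate. It says that $N$ is small compared with the gain $\gamma$ in \eqref{carl}.

\begin{lemma}\label{lemN}
There is $C_1$, depending only on $d$ and, under (A2), on $\beta$, such that for $\lambda\ge1$ and $s$ large,
$$
|N(x,t,z)|\le\frac{C_1}{\lambda}\,\gamma\,(1+|z|)\qquad\text{whenever }|z|\le m^\kappa.
$$
\end{lemma}
\begin{proof}
Let $R:=\|\hat y\|_\infty$ and $g_0(r):=r\,a(\ln|r|)$, with $g_0(0)=0$. There is a constant $\Gamma$, independent of $\lambda$ and $s$, such that
\begin{equation}\label{shift}
|g(\eta+r)-g(\eta)-g_0(r)|\le|r|\big(\Gamma+2h(\ln_+(2|r|))\big)\qquad\text{for }|\eta|\le R,\ r\in\R.
\end{equation}
For $|r|\le2R+2$ this holds because $g$ and $g_0$ are locally Lipschitz. For $|r|>2R+2$ we have $1\le|\eta+r|\le2|r|$, and we apply (H) at $\eta+r$. The remaining terms, $g(\eta)$ and $g_0(\eta+r)-g_0(r)$, are $O(|r|)$ because $g_0'$ grows at most like a power of $\ln|r|$.

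Take $r=e^wz$ with $0<|z|\le m^\kappa$. By \eqref{w1}, $\ln_+(2|r|)\le\varphi$. So \eqref{shift} and \eqref{w3} give, for $s$ large,
$$
|N|\le\frac{3\gamma}\lambda|z|+N_0,\qquad N_0:=|z|\,\big|a(w+\ln|z|)-a(w)\big|.
$$
If $|z|\le m^{-\kappa}$, then $N_0\le2m^{3-\kappa}\le\gamma/\lambda$ by \eqref{w3}. Otherwise $|\ln|z||\le\kappa\ln m$, and
$$
N_0\le\kappa|z|\,S\ln m,\qquad S:=\sup_{\sigma\le w+\kappa\ln m}|a'(\sigma)|.
$$
It remains to bound $S\ln m$ by a multiple of $\gamma/\lambda$.

Under (A1), $S\le(\ell\ell')(\varphi)$ by \eqref{w1}. Hence $S^{1/2}\le n^{1/2}/\lambda$. By \eqref{ellprop} we also have $S^{1/2}\le m^{3/4}$ for $s$ large. Therefore
$$
S\ln m\le\lambda^{-1}n^{1/2}m^{3/4}\ln m\le\gamma/\lambda.
$$

Under (A2), $S\le2|a'(w)|+6\beta(\kappa\ln m)^2$, and $\ln^3m=o(\gamma)$. Since $p\le3$, we have $|a'(w)|^{1/2}\le\sqrt{3\beta}\,\varphi$. We also have $|a'(w)|^{1/2}\le\gamma/m$ and $m\ge\lambda\varphi\ln\varphi$. As $x\mapsto\ln x/x$ decreases on $[e,\infty)$, for $s$ large
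$$
|a'(w)|\ln m\le\sqrt{3\beta}\,\gamma\,\varphi\,\frac{\ln m}m\le\sqrt{3\beta}\,\gamma\,\frac{\ln(\lambda\varphi\ln\varphi)}{\lambda\ln\varphi}\le2\sqrt{3\beta}\,\frac\gamma\lambda.
$$
\end{proof}

From now on we fix
\begin{equation}\label{lambda}
\lambda:=\max\Big(\lambda_0,\ (C_1+1)\big(1+|Q_T|^{1/2}+C_0\big)\Big).
\end{equation}
Let $N^\flat(x,t,z)$ be the value of $N(x,t,\cdot)$ at the projection of $z$ onto $[-m^\kappa,m^\kappa]$. It satisfies the bound of Lemma \ref{lemN} for all $z\in\R$. It is also Lipschitz in $z$, with a constant $K$ independent of $(x,t)$, because $\hat y$, $e^wm^\kappa$ and $a(w)$ are bounded.

For $b\in L^2(Q_T)$, let $(z_b,v_b)$ be given by Proposition \ref{proplin} with $A=a(w)$, and set
$$
(y_b,f_b):=(\hat y+e^wz_b,\ \hat f+e^wv_b),\qquad\Lambda b:=-\gamma^{-1}\big(e^{-w}\hat R+N^\flat(\cdot,\cdot,z_b)\big).
$$
Let $\B$ be the closed unit ball of $L^2(Q_T)$.

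\begin{prop}\label{propLambda}
For $s$ large, $\Lambda$ maps $\B$ continuously into a compact subset of $\B$. If $b\in\B$ and $b^\sharp:=\Lambda^Db$ is its $D$-th iterate, then $y_{b^\sharp}\in\mathcal Y$, $f_{b^\sharp}-\hat f\in L^\infty(q_T)$, and
\begin{equation}\label{sharp}
|y_{b^\sharp}|\le e^\varphi,\qquad|\Res(y_{b^\sharp},f_{b^\sharp})|\le K\,e^wm^{\kappa+1}\|b-\Lambda b\|_2\quad\text{a.e. in }Q_T,
\end{equation}
with $K$ independent of $b$.
\end{prop}
\begin{proof}
Lemma \ref{lemN}, \eqref{hat} and the Lipschitz bound on $N^\flat$ give
\begin{equation}\label{Lam}
|\Lambda b|\le\frac{C_1+1}\lambda\big(1+|z_b|\big),\qquad|\Lambda b_1-\Lambda b_2|\le K\,\frac{|z_{b_1-b_2}|}\gamma.
\end{equation}
As $\|z_b\|_2\le C_0\|b\|_2$, the first inequality and \eqref{lambda} yield $\Lambda(\B)\subset\B$. By the second one and the compactness in Proposition \ref{proplin}, $\Lambda$ turns weakly convergent sequences into strongly convergent ones. So $\Lambda$ is continuous and $\Lambda(\B)$ is compact.

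Combining \eqref{Lam} with \eqref{gain}, we get for $0\le i<D$
\begin{equation}\label{Lam2}
\|\Lambda b\|_{(i+1)}\le C\big(1+\|b\|_{(i)}\big),\qquad\|\Lambda b_1-\Lambda b_2\|_{(i+1)}\le K\|b_1-b_2\|_{(i)}.
\end{equation}
Hence $\|b^\sharp\|_{(D)}\le C$, where $C$ does not depend on $s$. By \eqref{point} and $m\ge s$, for $s$ large
$$
|z_{b^\sharp}|+m^{-4}|v_{b^\sharp}|\le Cm^{\kappa-1}\le m^\kappa.
$$
With \eqref{hat} and \eqref{w5}, this gives the bounds on $y_{b^\sharp}$ and $f_{b^\sharp}-\hat f$. It also shows that the truncation is inactive at $z_{b^\sharp}$. Thus, by \eqref{lin},
$$
\Res(y_{b^\sharp},f_{b^\sharp})=\hat R+e^w\gamma b^\sharp+e^wN(\cdot,\cdot,z_{b^\sharp})=e^w\gamma\,(b^\sharp-\Lambda b^\sharp).
$$
The second inequality of \eqref{Lam2}, used $D$ times, gives $\|b^\sharp-\Lambda b^\sharp\|_{(D)}\le K\|b-\Lambda b\|_2$. Since $\gamma m^{4D}\le m^{\kappa+1}$, \eqref{sharp} follows.
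\end{proof}

\begin{theorem}\label{thcontrol}
Let $d\ge1$ and let $g$ be locally Lipschitz and satisfy (H). Then \eqref{heat} is controllable at every time $T>0$. If $g(0)=0$, every $u_0\in L^\infty(\Omega)$ is driven to zero at time $T$ by a control in $L^\infty(q_T)$.
\end{theorem}
\begin{proof}
By Schauder's theorem, $\Lambda$ has a fixed point $b\in\B$. Then $b^\sharp=b$, and $(y_b,f_b)$ is a bounded trajectory by \eqref{sharp}. It joins $u_0$ to $y^\star(\cdot,T)$ by \eqref{lin}. For the null target, $\hat f=0$, so $f_b$ is bounded.
\end{proof}

\subsection{A uniformly convergent minimizing sequence}

We now assume in addition that $g\in C^1(\R)$ and that $g'$ is $\alpha$-H\"older on bounded intervals, for some $\alpha\in(0,1]$. We fix $s$ large.

Given $(y,f)\in\A$, let $(Y,F)$ be the pair provided by Proposition \ref{proplin} for $A=g'(y)$ and $b=\gamma^{-1}e^{-w}\Res(y,f)$. It satisfies
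\begin{equation}\label{newton}
Y_t-\Delta Y+g'(y)Y=F1_\omega+\Res(y,f),\qquad Y(\cdot,0)=Y(\cdot,T)=0.
\end{equation}
Up to the choice of weights, $-(Y,F)$ is the descent direction of \cite{LMM}.

\begin{lemma}\label{lemdesc}
Let $M,\bar E>0$. There are positive constants $K_1$ and $K_2$ such that the following holds for all $(y,f)\in\A$ with $\|y\|_\infty\le M$ and $E(y,f)\le\bar E$. For all $\tau\in[0,1]$, the pair $(y,f)-\tau(Y,F)$ belongs to $\A$, and
\begin{gather}
\|Y\|_\infty+\|F\|_\infty\le K_1E(y,f),\label{d1}\\
E\big((y,f)-\tau(Y,F)\big)\le(1-\tau)E(y,f)+K_2\big(\tau E(y,f)\big)^{1+\alpha}.\label{d2}
\end{gather}
The constant $K_1$ does not depend on $\bar E$, and depends on $M$ only through an upper bound $\rho$ for $|g'|$ on $[-M,M]$.
\end{lemma}
\begin{proof}
We have $\|b\|_{(D-1)}\le CE(y,f)$. So \eqref{point} gives
\begin{equation}\label{d3}
|Y|+m^{-4}|F|\le K_\rho\,e^wm^{\kappa-1}E(y,f),
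\end{equation}
and \eqref{d1} follows from \eqref{w5}. By \eqref{newton},
$$
\Res\big((y,f)-\tau(Y,F)\big)=(1-\tau)\Res(y,f)+\big[g(y-\tau Y)-g(y)+\tau g'(y)Y\big].
$$
Both $y$ and $y-\tau Y$ are bounded by $M+K_1\bar E$, so the bracket is at most $K|\tau Y|^{1+\alpha}$ in modulus. By \eqref{d3},
$$
e^{-w}|Y|^{1+\alpha}\le Ke^{\alpha w}m^{2\kappa}E(y,f)^{1+\alpha},
$$
and $e^{\alpha w}m^{2\kappa}$ is bounded by \eqref{w5}. This proves \eqref{d2}.
\end{proof}

These estimates are useful only as long as the states remain bounded. To keep them bounded we prepare a list of restart points. We build it with the parameter $\tilde s=2s$, and we set $M_0:=\exp\tilde\Phi(1)$. By \eqref{ode}, $e^\varphi\le e^{\tilde\varphi}\le M_0$.

\begin{lemma}\label{lemrestart}
There is a sequence $(\tilde y_j,\tilde f_j)_{j\ge1}$ in $\A$ with $\|\tilde y_j\|_\infty\le M_0$ and $E(\tilde y_j,\tilde f_j)\to0$. Each term is obtained by solving finitely many linear problems of the form \eqref{lin}.
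\end{lemma}
\begin{proof}
Let $\tilde\Lambda$ be the map $\Lambda$ for the parameter $\tilde s$. Let $\Pi_j$ be the orthogonal projection onto the span of the first $j$ vectors of a Hilbert basis of $L^2(Q_T)$. The continuous map $\Pi_j\tilde\Lambda$ sends the $j$-dimensional ball $\Pi_j\B$ into itself. By Brouwer's theorem, the relatively open set
$$
\{b\in\Pi_j\B:\ \|b-\Pi_j\tilde\Lambda b\|_2<1/j\}
$$
is not empty. Scanning the dyadic grids of $\Pi_j\B$ one after another, we reach a point $b_j$ of this set after finitely many evaluations of $\tilde\Lambda$. The projections $\Pi_j$ converge to the identity uniformly on the compact set $\tilde\Lambda(\B)$. Hence $\|b_j-\tilde\Lambda b_j\|_2\to0$.

Let $(\tilde y_j,\tilde f_j)$ be the pair associated with $b_j^\sharp$ in Proposition \ref{propLambda}, for the parameter $\tilde s$. By \eqref{sharp} and \eqref{w5}, $\|\tilde y_j\|_\infty\le M_0$ and
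$$
E(\tilde y_j,\tilde f_j)\le K\,\|e^{\tilde w-w}\tilde m^{\kappa+1}\|_\infty\,\|b_j-\tilde\Lambda b_j\|_2\to0.
$$
\end{proof}

\noindent\textbf{Algorithm.} Choose $(y_0,f_0)\in\A$ and $M\ge\max(M_0+1,\|y_0\|_\infty)$. Given $(y_k,f_k)$, let $E_k:=E(y_k,f_k)$.
\begin{enumerate}
\item Compute the pair $(Y_k,F_k)$ of \eqref{newton} at $(y_k,f_k)$.
\item Let $\tau_k$ be the largest of the numbers $1,\frac12,\frac14,\dots$ such that
\begin{equation}\label{armijo}
E\big((y_k,f_k)-\tau_k(Y_k,F_k)\big)\le(1-\tau_k/2)E_k.
\end{equation}
\item If $\|y_k-\tau_kY_k\|_\infty\le M$, set $(y_{k+1},f_{k+1}):=(y_k,f_k)-\tau_k(Y_k,F_k)$. Otherwise \emph{restart}: let $(y_{k+1},f_{k+1})$ be the first pair $(\tilde y_j,\tilde f_j)$ not used so far.
\end{enumerate}
Steps 1 and 2 are a damped Newton step with Armijo's rule (see \cite{Deuflhard}).

\begin{theorem}\label{thmain}
Let $d\ge1$. Assume that $g$ satisfies (H) and that $g'$ is locally $\alpha$-H\"older, $\alpha\in(0,1]$. Let $\lambda$ be given by \eqref{lambda} and let $s$ be large. Then, for every $(y_0,f_0)\in\A$, the algorithm is well defined and restarts finitely many times. There is a bounded trajectory $(y,f)$ with $y(\cdot,0)=u_0$ and $y(\cdot,T)=y^\star(\cdot,T)$, and there are $K$ and $k_0$, such that for $k\ge k_0$
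\begin{equation}\label{rate}
\|y-y_k\|_\infty+\|f-f_k\|_\infty\le KE_k,\qquad\tau_k=1,\qquad E_{k+1}\le\min\big(KE_k^{1+\alpha},\,E_k/2\big).
\end{equation}
No restart occurs in either of the following cases:
\begin{itemize}
\item[(a)] $g'$ is bounded, $(y_0,f_0)\in\A$ is arbitrary and $M$ is large enough;
\item[(b)] (H) holds with $a=0$, $|g'(r)|\le h(\ln_+|r|)$ for all $r$, and $(y_0,f_0)=(\hat y,\hat f)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\bar E:=1+E_0+\sup_jE(\tilde y_j,\tilde f_j)$. Let $K_1,K_2$ be given by Lemma \ref{lemdesc}, and let $\varepsilon:=(2K_2)^{-1/\alpha}$. Suppose that $\|y_k\|_\infty\le M$ and $E_k\le\bar E$. By \eqref{d2}, every $\tau\in(0,1]$ with $\tau E_k\le\varepsilon$ passes the test \eqref{armijo}. So $\tau_k$ exists, and the two bounds hold at index $k+1$. The algorithm is therefore well defined.

\emph{Restarts.} Let $k'\le k$, and suppose that there is no restart at the steps $k',\dots,k-1$. For these steps \eqref{armijo} reads $\tau_iE_i\le2(E_i-E_{i+1})$, and $\tau_kE_k\le2E_k$ holds trivially. With \eqref{d1}, we obtain
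\begin{equation}\label{length}
\sum_{i=k'}^k\tau_iE_i\le2E_{k'},\qquad\sum_{i=k'}^k\tau_i\big(\|Y_i\|_\infty+\|F_i\|_\infty\big)\le2K_1E_{k'}.
\end{equation}
In particular $\|y_k-\tau_kY_k\|_\infty\le\|y_{k'}\|_\infty+2K_1E_{k'}$. Choose $j_*$ such that $2K_1E(\tilde y_{j_*},\tilde f_{j_*})\le1$. If the algorithm ever restarts from this pair, then by induction all later trial states are bounded by $M_0+1\le M$. Hence there are at most $j_*$ restarts.

\emph{Convergence.} Consider the steps after the last restart. If $E_k>\varepsilon$, then $\tau_k\ge\varepsilon/(2E_k)$, so $E_{k+1}\le E_k-\varepsilon/4$. This can happen at most $4\bar E/\varepsilon$ times. Afterwards $E_k\le\varepsilon$, so that $\tau_k=1$ and $E_{k+1}\le K_2E_k^{1+\alpha}\le E_k/2$.

By \eqref{length}, $(y_k,f_k-\hat f)$ converges in $L^\infty$ to some $(y,f-\hat f)$, and the first estimate of \eqref{rate} holds with the constant $2K_1$. Since $e^w$ is bounded, $\Res(y_k,f_k)\to0$ in $L^\infty(Q_T)$. Thus $(\partial_t-\Delta)y_k\to f1_\omega-g(y)$ in $L^2(Q_T)$. By the energy estimate, $y_k\to y$ in $L^2(0,T;H_0^1(\Omega))\cap C([0,T];L^2(\Omega))$. So $(y,f)$ is a bounded trajectory with the required initial and final values.

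\emph{Case (a).} Here $K_1$ does not depend on $M$, and it suffices that $M\ge\|y_0\|_\infty+2K_1E_0$.

\emph{Case (b).} We show by induction that no restart occurs and that $|y_k-\hat y|\le e^wm^\kappa$. Assume this up to the index $k$, and let $i\le k$. By \eqref{hat}, $|y_i|\le e^\varphi$. By \eqref{w3}, $|g'(y_i)|\le h(\varphi)\le\gamma/\lambda$. The potential $g'(y_i)$ is therefore adapted, and \eqref{d3} holds with a constant $C$ independent of $s$. Since $E_0\le1$, \eqref{length} gives
$$
|y_k-\tau_kY_k-\hat y|\le Ce^wm^{\kappa-1}\sum_{i=0}^k\tau_iE_i\le2Ce^wm^{\kappa-1}\le e^wm^\kappa,
$$
provided that $s\ge2C$. The trial state is then bounded by $e^\varphi\le M_0$, and it is accepted.
\end{proof}

\subsection{Additional remarks}

\begin{remark}\label{remL2}
Suppose that $|g'(r)|=O(|r|^q)$ at infinity for some $q<4/d$. For $u_0\in L^2(\Omega)$, the uncontrolled equation then has a local solution that is bounded at positive times \cite{Weissler,BC}. One lets the system evolve freely for a short time and applies Theorems \ref{thcontrol} and \ref{thmain} on the remaining interval. This covers examples (i) and (ii), as well as cases (a) and (b).
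\end{remark}

\begin{remark}
Case (a) contains the nonlinearities of \cite{LMM}, now in every dimension and with uniform convergence of states and controls. Case (b) contains those of \cite{LM}, without the restriction $d=1$, the smallness in \eqref{old} or the uniformity of the H\"older bound. Keeping the iterates in a region where one Carleman parameter suffices, as in case (b), is the strategy of \cite{LM}. Our set $\A$ of initial guesses consists of bounded states, so it differs from that of \cite{LMM}. That paper is stated for Lipschitz domains; we work with $C^2$ domains, the usual setting of the Carleman estimate on which it relies.
\end{remark}

\begin{remark}
When $a\ne0$, Lemma \ref{lemN} bounds $N$ but not $\partial_zN$. Where $|y|$ is much smaller than $e^w$, the potential $g'(y)$ need not be adapted. This is why the argument of case (b) does not extend, and why the algorithm includes restarts.
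\end{remark}

\section{Illustrations}\label{secex}

\subsection{Examples}

Multiplying $\ell$ by $\Gamma\ge1$ multiplies $\ell\ell'$ and $h$ by $\Gamma^2$. It is therefore enough to check (A1) and (H) up to constant factors and for large arguments. For $\ell=\ell_*$, as $\sigma\to\infty$,
$$
(\ell\ell')(\sigma)\sim\sigma\ln^2\sigma,\qquad h(\sigma)\sim\sigma^{3/2}\ln^2\sigma.
$$
We take for $\ell$ a large multiple of $\ell_*$.

The choice $a=0$ covers every $g$ that is $O(|r|\ln^{3/2}|r|\,(\ln\ln|r|)^2)$, and in particular (i) with $p\le3/2$. Likewise, case (b) of Theorem \ref{thmain} applies whenever $g'(r)=O(\ln^{3/2}|r|\,(\ln\ln|r|)^2)$.

For $p>1$, the difference $\ln^p(1+|r|)-\ln^p|r|$ is bounded on $|r|\ge1$. Example (i) with $1<p\le2$ thus satisfies (H) with $a(\sigma)=\beta\sigma_+^p$ and (A1). Example (ii) satisfies (H) with (A2). The same functions $a$ work for the sums in (iii). In (i) with $p\ge1$ and in (ii), $g'$ is locally Lipschitz, so the convergence in Theorem \ref{thmain} is quadratic.

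\subsection{Optimality in the dissipative case}

For $g(r)=r\,\ell(\ln|r|)^2$, condition \eqref{osgood} says that $\int^\infty(rg(r))^{-1/2}dr=\infty$. In other words, the condition of Keller \cite{Keller} and Osserman \cite{Osserman} fails. It cannot be weakened. The necessity part below follows the barrier argument of Ani\c{t}a and Tataru \cite{AT}; the new part is the sufficiency.

\begin{theorem}\label{thKO}
Let $\Omega\setminus\overline\omega\neq\emptyset$ and let $\ell\in C^2([0,\infty))$ satisfy \eqref{reg}. Let $g$ be locally Lipschitz, with $g(0)=0$ and $g(r)=r\,\ell(\ln|r|)^2$ for large $|r|$. Then \eqref{heat} is null controllable at every time $T>0$ if and only if $\int_0^\infty d\sigma/\ell(\sigma)=\infty$.
\end{theorem}
\begin{proof}
Suppose that the integral diverges. Choose $a\in C^1(\R)$, vanishing on $(-\infty,0]$ and equal to $\ell^2$ for large $\sigma$. Then (A1) and (H) hold for a large multiple of $\ell$, and Theorem \ref{thcontrol} applies.

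Suppose now that it converges. For small $\eta>0$, define $\Psi(\eta)$ by $\int_{\Psi(\eta)}^\infty d\sigma/\ell(\sigma)=\eta$. Then $\Psi'=-\ell(\Psi)$ and $\Psi(0^+)=\infty$. Take a ball $B_R=B(x_0,R)$ whose closure lies in $\Omega\setminus\overline\omega$, and let
$$
U(x):=\exp\Psi\big(\varepsilon(R^2-|x-x_0|^2)\big).
$$
For small $\varepsilon$, the function $U$ is large throughout $B_R$. With $\ell$ and $\ell'$ evaluated at $\ln U$, \eqref{ellprop} gives
$$
\frac{\Delta U}U=4\varepsilon^2|x-x_0|^2(\ell^2+\ell\ell')+2d\varepsilon\ell\le\ell^2.
$$
So $-U$ is a stationary subsolution in $B_R$ that tends to $-\infty$ at $\partial B_R$.

Let $(y,f)$ be any bounded trajectory with $u_0=1$. Comparison on balls slightly smaller than $B_R$ gives $y\ge-U$ in $B_R\times(0,T)$. A second comparison gives $y\ge\underline y$ in $B_{R/2}$, where $\underline y$ is the local solution of the uncontrolled equation in $B_{R/2}$ with initial value $1$ and boundary value $-U$. The function $\underline y$ depends neither on $f$ nor on $T$, and it is positive near $x_0$ on some time interval $[0,T_0]$. Hence $y(\cdot,T)\ne0$ whenever $T\le T_0$.
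\end{proof}

For instance, $\ell(\sigma)=(e+\sigma)\ln^{q/2}(e+\sigma)$ with $q\ge0$ gives $g(r)\sim r\ln^2|r|\,(\ln\ln|r|)^q$. This equation is null controllable at all times exactly when $q\le2$.

\section{Conclusions and perspectives}\label{secconcl}

The exponent $3/2$ restricts only the irregular part of $g(r)/r$. A part that is a regular function of $\ln|r|$ can be frozen along the Carleman weight. With either sign, it may then grow up to the Keller--Osserman threshold, and the focusing model may grow up to $\ln^3|r|$. In this whole range, a controlled pair is the uniform limit of a sequence that converges with order $1+\alpha$.

Three questions remain open here. The first is small-time controllability for even nonlinearities such as $|r|\ln^p(1+|r|)$ with $3/2<p\le2$, where the leading part of $g(y)/y$ depends on the sign of $y$ and cannot be frozen. The second is whether $p=3$ is a true threshold in the focusing case; in our proof it is the point where the remainder in Lemma \ref{lemN} reaches the size of $\gamma$. The third is whether the restarts can be removed, or their grid search replaced by an efficient procedure, beyond cases (a) and (b) of Theorem \ref{thmain}. We have not carried out numerical experiments.

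\end{document}
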